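\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Rcc}{\mathrm{R}^{\mathrm{cc}}}
\newcommand{\Rdt}{\mathrm{R}^{\mathrm{dt}}}
\newcommand{\DISJ}{\mathrm{DISJ}}
\newcommand{\OR}{\mathrm{OR}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\TV}{d_{\mathrm{TV}}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{example}{Example}
\newtheorem*{rem}{Remark}

\title{A randomized lifting theorem for the disjointness gadget}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A lifting theorem bounds the communication complexity of a composed function $f\circ g^n$ from below by the query complexity of $f$ times the cost of the gadget $g$. For randomized protocols such theorems are known when $g$ has small discrepancy. Chattopadhyay, Filmus, Koroth, Meir and Pitassi \cite{CFKMP} asked for one in which the gadget is \emph{set disjointness}, whose discrepancy is large. In this paper we answer their question. We show that if $m\geq C\log n$, then for every total or partial Boolean function $f$ on $n$ bits the randomized communication complexity of $f\circ\DISJ_m^n$ is, up to a constant factor, $m$ times the randomized query complexity of $f$. The result also covers search problems, because our decision tree reproduces the distribution of transcripts exactly. The proof adapts the \emph{uniform covering} induction of Fawzi and Parrilo \cite{FP} from matrices to protocols, and combines it with a decomposition of products of martingales and with information inequalities for unique disjointness.
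\end{abstract}

\section{Introduction}

\subsection{Preliminaries}

Let $f$ be a function or a search problem on $n$ bits and let $g$ be a two-party Boolean function, called the \emph{gadget}. In the composed problem $f\circ g^n$, Alice holds $x_1,\dots,x_n$, Bob holds $y_1,\dots,y_n$, and they must solve $f$ on the string $z$ given by $z_i=g(x_i,y_i)$. They can always run a decision tree for $f$ and evaluate one copy of $g$ for each query. A \emph{lifting theorem} states that nothing much better is possible. Raz and McKenzie \cite{RM} proved the first such theorem, for deterministic protocols. For randomized protocols, G\"o\"os, Pitassi and Watson \cite{GPW} proved one for the index gadget. Chattopadhyay et al.\ \cite{CFKMP} and then Manor and Meir \cite{MM} treated gadgets whose discrepancy under the uniform distribution is at most inverse polynomial in $n$. In their theorems a query is worth $\Omega(\log(1/\mathrm{disc}(g)))$ bits of communication.

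These results miss one of the central functions of communication complexity. For $x,y\subseteq\{1,\dots,m\}$ let $\DISJ_m(x,y)$ be $0$ if the sets are disjoint and $1$ otherwise (the opposite convention only negates the inputs of $f$). The randomized communication complexity and the information complexity of $\DISJ_m$ are both $\Theta(m)$ \cite{KS,Raz,BJKS}. However its discrepancy is $\Omega(1/m)$ under every distribution, so discrepancy accounts for only $O(\log m)$ of these bits. Chattopadhyay et al.\ conjectured that a query is worth the information complexity of $g$ whenever the latter is at least a large multiple of $\log n$, and they singled out the disjointness gadget as an open problem in its own right \cite[Section 1.4]{CFKMP}. This is the problem we solve here.

The partial results that we know of lose either in $m$ or in $f$. One can embed gadgets of small discrepancy in $\DISJ_m$, but this requires $m$ to be polynomial in $n$ and yields only a small power of $m$ per query. Theorems for constant-size gadgets \cite{GP,ABK} can be applied to $f\circ\OR$ and keep the factor $m$, but they replace query complexity by block sensitivity or an adversary bound, which can be far smaller. Recent theorems for arbitrary gadgets are also stated in terms of weaker measures of $f$, such as sensitivity \cite{Iyer} or influence \cite{Saw}. Tight bounds are known for particular outer functions, for instance for AND \cite{JKS}.

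\paragraph{Formal statement of result} We write $\Rcc_\alpha$ and $\Rdt_\alpha$ for public-coin communication complexity and randomized query complexity with error $\alpha$, and we omit the subscript when $\alpha=1/3$.

\begin{thm}[Main]\label{thm:main}
There are absolute constants $C,\kappa>0$ with the following property. Let $n\geq2$ and $m\geq C\log n$. Then there is a distribution $\mu_0$ on pairs of disjoint subsets of $\{1,\dots,m\}$, and a distribution $\mu_1$ on pairs with exactly one common element, such that:
\begin{enumerate}
\item[(i)] For every randomized protocol on $n$ pairs of sets that communicates at most $c$ bits, there is a randomized decision tree which, on every $z\in\{0,1\}^n$, makes at most $c/(\kappa m)$ queries in expectation and outputs the public coin and the transcript with exactly the distribution they have on inputs drawn from $\mu_{z_1}\times\dots\times\mu_{z_n}$.
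\item[(ii)] For every search problem $f$ on $n$ bits, every $\alpha\geq0$ and every $\delta>0$,
\[ \Rcc_\alpha(f\circ\DISJ_m^n)\;\geq\;\kappa\,\delta\,m\cdot\Rdt_{\alpha+\delta}(f). \]
\item[(iii)] For every total or partial Boolean function $f$ on $n$ bits,
\[ \Rcc(f\circ\DISJ_m^n)\;=\;\Theta\bigl(m\cdot\Rdt(f)\bigr). \]
\end{enumerate}
\end{thm}

Only pairs with at most one common element are used. Hence the lower bounds hold for every gadget that contains \emph{unique disjointness} on $m$ elements as a submatrix. The inner product modulo $2$ is an example, so the randomized lifting theorem of \cite{CFKMP} for that gadget (with constant error) is a special case. Part (iii) can also be read as a lifting theorem with a one-bit gadget: for every function of the form $\phi=f\circ\OR_m^n$, the communication complexity of $\phi(x\wedge y)$ is $\Theta(\Rdt(\phi))$. Indeed, it is at most $2\Rdt(\phi)\leq2m\Rdt(f)$.

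\paragraph{Strategy of proof} The proofs in \cite{GPW,CFKMP,MM} follow the protocol round by round and maintain one pseudorandom rectangle on all the blocks. We use instead an induction on the blocks, modelled on the argument by which Fawzi and Parrilo \cite{FP}, extending Kaibel and Weltge \cite{KW}, bounded the size of block-diagonal semidefinite lifts of the correlation polytope. Their idea is to solve a base case \emph{uniformly}, by operations that act on rows and columns separately. Such a solution can be applied for all values of the remaining coordinates at once, and it produces objects of the same kind on fewer coordinates. We introduce the corresponding notion for protocols and call it a \emph{uniform simulation}. It replaces one block of the input by a rarely queried oracle bit. The proof has two parts. First we show that a uniform simulation which pays for its queries with information gives a lifting theorem. Then we construct one for unique disjointness.

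The second part uses several known tools. Conditional information and the Hellinger cut-and-paste argument come from \cite{BJKS}. The linear relation between information and advantage for disjointness is due to Braverman and Moitra \cite{BM}. Our $4\times4$ cell is the versatile gadget of G\"o\"os and Pitassi \cite{GP}. The idea of stopping a protocol in order to compare its information on $0$-inputs and on $1$-inputs is from \cite{GJPW}. Postponing a query until two conditional laws disagree is familiar from composition theorems for decision trees \cite{GLSS,BB}. The new ingredients are the induction on protocols and the two-player simulation of Section \ref{sec:xor}.

\paragraph{Organization} Sections \ref{sec:defs} and \ref{sec:review} contain the definitions and recall the argument of \cite{FP}. Section \ref{sec:induction} defines uniform simulations and carries out the induction. We construct a uniform simulation for one-bit inputs in Section \ref{sec:xor} and for disjointness in Section \ref{sec:disj}, where we also deduce Theorem \ref{thm:main}. The information inequality needed there is proved in Appendix \ref{sec:app}.

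\section{Proof of main result}

\subsection{Definitions}\label{sec:defs}

\paragraph{Protocols with queries} The induction passes through objects that are partly protocols and partly decision trees.

\begin{defn}[Protocol]
A \emph{private-coin protocol} is a finite rooted tree with three kinds of internal nodes. At a node $v$ of Alice, she selects a child according to a distribution $p_v(\cdot\,|\,x)$ that depends on her input $x$. Nodes of Bob are analogous. An \emph{oracle node} queries a specified bit of a string $z$ and moves to the corresponding child. The \emph{transcript} $\Pi$ is the leaf that is reached, and the \emph{length} is the depth of the tree. A \emph{protocol} first draws a public coin $R$ and then runs a private-coin protocol that depends on $R$.
\end{defn}

A player's node may have any finite number of children. If the oracle answers on the path to $v$ agree with $z$, then $v$ is reached with probability $a_x(v)b_y(v)$, where $a_x(v)$ and $b_y(v)$ are the products of Alice's and of Bob's transition probabilities along the path. We allow the players to keep private random state. This adds no generality: summing over each player's private states again gives a product $a_x(v)b_y(v)$, and the transition probabilities are the ratios of consecutive factors.

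Once $z$ is fixed, the oracle nodes are deterministic and can be contracted. A protocol in which the players have no inputs is a randomized decision tree.

\begin{defn}[Source]
A \emph{source} is a pair of distributions, indexed by $s\in\{0,1\}$, of an input $Z=(X,Y)$ together with a variable $S$ whose law does not depend on $s$. We call $S$ the \emph{side information} and write $\mu_s$ for the law of $Z$. A protocol run on the source receives only $Z$. We write $I_s$ for mutual information in the case $s$.
\end{defn}

\paragraph{Some notation and standard facts} Entropy and information are measured in nats. The Hellinger distance is defined by $h^2(P,Q)=1-\sum_v\sqrt{P(v)Q(v)}$. The function $h$ is a metric and $h^2$ is jointly convex. Let $B$ be uniform on $M$ values and let $P_b$ be the law of $\Pi$ given $B=b$. Then
\begin{align}
\tfrac12h^2(P_0,P_1)\;\leq\; I(B;\Pi)&\;\leq\;\TV(P_0,P_1)&&\text{if }M=2,\label{eq:bit}\\
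I(B;\Pi)&\;\leq\;72(1+\ln M)\,\EE\,h^2(P_B,Q)&&\text{for every }Q.\label{eq:upper}
\end{align}
The first inequality in \eqref{eq:bit} follows from $\KL\geq2h^2$ and the triangle inequality, and the second from the convexity of information in the channel. For \eqref{eq:upper}, let $\bar P=\EE P_B$. On $[0,M]$ we have $t\ln t-t+1\leq9(1+\ln M)(\sqrt t-1)^2$, as one checks separately for $t\leq4$ and $t\geq4$. Thus $\KL(P_b\|\bar P)\leq18(1+\ln M)h^2(P_b,\bar P)$. Convexity and the triangle inequality give $\EE h^2(P_B,\bar P)\leq4\,\EE h^2(P_B,Q)$. All constants hidden in $O(\cdot)$ are absolute.

\subsection{Review of the induction argument of Fawzi and Parrilo \cite{FP}}\label{sec:review}

The \emph{atoms} of \cite{FP} are the nonnegative $2^n\times2^n$ matrices that factor through a given cone and vanish on uniquely intersecting pairs. The aim is to show that an atom is positive on few disjoint pairs. If the last $n-d$ coordinates are frozen to a disjoint pair, what remains is an atom on $d$ coordinates, and this small atom changes with the frozen values. A \emph{uniform covering} is a single list of rectangles that serves all the small atoms: the positive disjoint entries of each of them can be matched to distinct rectangles of the list that contain them.

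Summing the blocks of the large atom over one rectangle amounts to one operation on the row factors and another on the column factors. The result is therefore an atom on $n-d$ coordinates, and the argument can be repeated. For $d=1$ and rank one the base case is an observation about $2\times2$ matrices: a zero entry forces another zero in the same row or column.

In our setting the atoms are protocols. Freezing all blocks but one leaves a protocol on a single block. Alice's half of it depends on her frozen inputs and Bob's half on his, so neither player knows the whole of it. We need one recipe that serves all such protocols and acts on the two halves separately.

\subsection{The uniform simulation property and an induction lemma}\label{sec:induction}

\begin{defn}[{\bf Uniform simulation}]\label{def:us}
Fix a source and integers $T,K$. A \emph{uniform simulation} for length $T$ with $K$ records assigns, to every private-coin protocol $\pi$ of length at most $T$ on inputs $(X,Y)$, a protocol $\hat\pi$ without inputs. The protocol $\hat\pi$ may query the oracle bits of $\pi$ and one new bit $s$. Its public coin consists of a sample of $S$ and an independent uniform bit $\omega$. We require the following, for every value of $s$ and of the other oracle bits, where $\theta$ denotes the probability that $s$ is queried.
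\begin{enumerate}
\item[(U1)] The tree of $\hat\pi$ depends only on the public coin and on the tree of $\pi$, and it is longer by at most $6$. Alice's transition probabilities in $\hat\pi$ are determined by the public coin and by her own transition probabilities in $\pi$. The same holds for Bob.
\item[(U2)] Each leaf of $\hat\pi$ determines a leaf $\Pi$ of $\pi$, and the queries to bits other than $s$ are those on the path to $\Pi$. The pair $(S,\Pi)$ has the same law as when $\pi$ is run on the source in the case $s$.
\item[(U3)] The transcript of $\hat\pi$ is determined by the public coin, the oracle bits, $\Pi$, and a \emph{record} $E$. The record lies in a fixed set of size $K$ and is blank unless $s$ is queried. Moreover $I(\omega;\Pi\,|\,S)\leq2\theta$.
\end{enumerate}
The simulation has \emph{rate} $(\Lambda,\eps)$, where $0<\eps\leq1$, if we always have
\[ \Lambda\theta\;\leq\; I_s(Z;\Pi\,|\,S)+\eps, \]
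the information being that of $\pi$ run on the source.
\end{defn}

\begin{thm}\label{thm:induction}
Suppose that a source has a uniform simulation for length $c+6n$ with $K$ records and rate $(\Lambda,\eps)$, where $\Lambda\geq4+2\ln(K/\eps)$. Then every protocol on $n$ blocks that has no oracle nodes and communicates at most $c$ bits can be simulated exactly on $\mu_{z_1}\times\dots\times\mu_{z_n}$ by a randomized decision tree with at most $2(c+2n\eps)/\Lambda$ expected queries on every $z$.
\end{thm}

Let $\pi_0$ be the given protocol. We define protocols $\pi_1,\dots,\pi_n$, where $\pi_i$ takes the blocks $i+1,\dots,n$ as input and may query $z_1,\dots,z_i$. Write $R_i$ and $\Pi_i$ for its public coin and its transcript. To obtain $\pi_i$, freeze $R_{i-1}$ and the inputs $x_{>i},y_{>i}$ in $\pi_{i-1}$, and apply the uniform simulation to the resulting protocol on block $i$, with $s=z_i$. By (U1) the new tree does not depend on the frozen inputs, Alice's new probabilities do not depend on $y_{>i}$, and Bob's do not depend on $x_{>i}$. Hence $\pi_i$ is a protocol. Its length is at most $c+6i$ and its public coin is $R_i=(R_{i-1},S_i,\omega_i)$.

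This construction does not depend on $z$. For the analysis fix $z$, and draw the pairs $(Z_j,S_j)$ of the remaining blocks independently from the source in the case $z_j$. Define
\[ \Psi_i=I(Z_{>i};\Pi_i\,|\,R_i,S_{>i}),\qquad \theta_i=\Pr[\pi_i\text{ queries }z_i]. \]

\begin{lem}\label{lem:step}
For $i=1,\dots,n$ we have $\Psi_i\leq\Psi_{i-1}-\Lambda\theta_i/2+2\eps$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:step}]
Put $A=(R_{i-1},S_{\geq i})$. By the chain rule,
\[ \Psi_{i-1}=I(Z_{>i};\Pi_{i-1}\,|\,A)+I(Z_i;\Pi_{i-1}\,|\,A,Z_{>i}). \]
The last term is the average of $I_{z_i}(Z;\Pi\,|\,S)$ over the frozen protocols, so it is at least $\Lambda\theta_i-\eps$.

By (U2), the triple $(A,Z_{>i},\Pi_{i-1})$ has the same law in $\pi_i$ as in $\pi_{i-1}$. Let $E_i$ be the record. Since $\omega_i$ is independent of $(A,Z_{>i})$, condition (U3) gives
\begin{align*}
\Psi_i&\leq I(Z_{>i};\Pi_{i-1},\omega_i,E_i\,|\,A)\\
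&\leq I(Z_{>i};\Pi_{i-1}\,|\,A)+I(\omega_i;\Pi_{i-1}\,|\,A,Z_{>i})+H(E_i)\\
&\leq \Psi_{i-1}-\Lambda\theta_i+\eps+2\theta_i+H(E_i).
\end{align*}
The record is blank with probability at least $1-\theta_i$, and therefore
\[ H(E_i)\leq\theta_i\ln K+\theta_i\ln(e/\theta_i)\leq\theta_i\ln(K/\eps)+\eps, \]
where we used $\theta\ln(e\eps/\theta)\leq\eps$. The assumption on $\Lambda$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:induction}]
The protocol $\pi_n$ has no inputs, so it is a randomized decision tree. By repeated use of (U2), its run determines each pair $(R_i,\Pi_i)$ with the law that this pair has in $\pi_i$. In particular it simulates $\pi_0$ exactly, and it queries $z_i$ with probability $\theta_i$. We have $\Psi_0\leq c$ and $\Psi_n=0$. Summing Lemma \ref{lem:step} over $i$ gives $\sum_i\theta_i\leq2(c+2n\eps)/\Lambda$.
\end{proof}

\subsection{A uniform simulation for one-bit inputs}\label{sec:xor}

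In the \emph{sign source}, Alice holds $\xi\in\{\pm1\}$, Bob holds $\eta\in\{\pm1\}$, and the pair is uniform subject to $\xi\eta=\sigma$, where $\sigma=(-1)^s$. There is no side information. For a private-coin protocol on these inputs, with its oracle bits fixed, let $P_{\xi\eta}$ be the law of the transcript on input $(\xi,\eta)$ and put $h_0=h(P_{++},P_{--})$.

\begin{thm}\label{thm:xor}
For all $T\geq1$ and $N\geq2$, the sign source has a uniform simulation for length $T$ with $(1+2TN)(1+4T)$ records in which
\[ \theta\leq216\,h_0^2+4^{1-N}. \]
\end{thm}

We call the run on independent uniform signs the \emph{neutral run}, and we write $P$ for its law. At a node $v$ define the \emph{biases} of the two players by
\[ u(v)=\frac{a_+(v)-a_-(v)}{a_+(v)+a_-(v)},\qquad w(v)=\frac{b_+(v)-b_-(v)}{b_+(v)+b_-(v)}. \]
Nodes where a denominator vanishes will never be reached. Note that Alice can compute $u$ and Bob can compute $w$. The next lemma is a quantitative form of the observation on $2\times2$ matrices of rank one.

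\begin{lem}\label{lem:rankone}
On the sign source the transcript has law $(1+\sigma uw)P$. With $u$ and $w$ evaluated at the leaf,
\[ \EE_P(u^2+w^2)\leq2h_0^2,\qquad \TV\bigl((1+uw)P,(1-uw)P\bigr)\leq h_0^2,\qquad h(P_{\xi+},P_{\xi-})\leq2h_0. \]
\end{lem}

\begin{proof}
We have $P_{\xi\eta}=(1+\xi u)(1+\eta w)P$, which gives the first claim. Next,
\[ 1-h_0^2=\EE_P\sqrt{(1-u^2)(1-w^2)}\leq1-\tfrac12\EE_P(u^2+w^2). \]
The total variation distance equals $\EE_P|uw|\leq\frac12\EE_P(u^2+w^2)$. Finally
\[ 1-h^2(P_{\xi+},P_{\xi-})=\EE_P(1+\xi u)\sqrt{1-w^2}\geq1-2\EE_Pw^2.\qedhere \]
\end{proof}

\begin{example}
Suppose each player sends one noisy copy of his or her sign, so that $|u|=|w|=\lambda$ at the end. The target law is the mixture
\[ (1-\lambda^2)P+\lambda^2\Bigl(1+\sigma\frac u\lambda\frac w\lambda\Bigr)P. \]
Thus the players may ignore $\sigma$ with probability $1-\lambda^2$, provided they exaggerate its effect in the remaining case. In general the right scale $\lambda$ changes with time and neither player knows it. We handle this by splitting $uw$ into dyadic scales, as in the atomic decomposition of martingales.
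\end{example}

\begin{proof}[Proof of Theorem \ref{thm:xor}]
\emph{Refining the neutral run.} Put $\lambda_\ell=2^{-\ell}$ for $2\leq\ell\leq N$ and $\lambda_{N+1}=0$. We first divide each message into private steps so that the biases do not jump over these values.

In the neutral run Alice moves from her node $v$ to a child $v'$ with probability
\[ q(v')=\frac{a_+(v')+a_-(v')}{a_+(v)+a_-(v)}, \]
and $\sum_{v'}q(v')u(v')=u(v)$. She will make this choice through a private martingale of probability vectors on the support of $q$, which starts at $q$ and ends at a point mass. When the current vector is $q'$, her current bias is $u=\sum_{v'}q'(v')u(v')$.

Let $M$ be the largest value of $|u|$ since the start of the run. If $\lambda_{\ell+1}\leq M<\lambda_\ell$, her next step has \emph{level} $\ell$. In this step she writes the current vector as a convex combination of extreme points of the polytope of probability vectors whose bias lies in $[-\lambda_\ell,\lambda_\ell]$, and she moves to one of them with the corresponding probability. An extreme point is either a point mass, which completes the message, or has bias $\pm\lambda_\ell$, which ends level $\ell$. If $M\geq1/4$, she completes the message in a single step. Bob proceeds in the same way.

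We keep the letter $P$ for the law of this refined run. It has boundedly many steps, and each player's probabilities depend only on the transcript and on that player's own earlier steps. The biases $u,w\in[-1,1]$ are martingales that start at $0$. The first changes only at Alice's steps and the second only at Bob's.

Let $\tau$ be the first time at which a player whose bias is $\pm1/4$ is about to make a step, or the end of the run if this never happens. Let $U_\ell$ be the sum of the increments of $u$ over the steps of level $\ell$ made so far, and let $U_{\geq\ell}=\sum_{\ell'\geq\ell}U_{\ell'}$. Define $U_{>\ell}$, $W_\ell$ and $W_{\geq\ell}$ similarly. All of these are martingales. The steps of level at least $\ell$ form an initial segment of a player's steps, so
\[ |U_{\geq\ell}|,\ |U_{>\ell}|,\ |W_{\geq\ell}|\leq\lambda_\ell,\qquad |U_\ell|,\ |W_\ell|\leq2\lambda_\ell. \]
Every step made before $\tau$ has a level. Hence, up to time $\tau$,
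\begin{equation}\label{eq:scales}
uw=\sum_{\ell=2}^N\bigl(U_\ell W_{\geq\ell}+W_\ell U_{>\ell}\bigr).
\end{equation}

Suppose that $L$ is a nonnegative martingale which one player can compute and which changes only at that player's steps. We say that the player \emph{plays} $L$ if he or she multiplies the probability of each step by the ratio of the new value of $L$ to the old one. If the two players play $L$ and $L'$ from some time on, the continuation has density $LL'$ with respect to the neutral run, divided by the initial value of $LL'$.

\emph{The simulation.} The bit $\omega$ names one player as the \emph{leader}. The leader privately picks a level $\ell$ with probability $4\lambda_\ell^2$, and picks no level with the remaining probability. This is possible because $\sum_\ell4\lambda_\ell^2\leq1/3$. If a level is picked, put
\[ (F,G)=\Bigl(\frac{U_\ell}{2\lambda_\ell},\frac{W_{\geq\ell}}{\lambda_\ell}\Bigr)\ \text{ if Alice leads},\qquad
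(F,G)=\Bigl(\frac{W_\ell}{2\lambda_\ell},\frac{U_{>\ell}}{\lambda_\ell}\Bigr)\ \text{ if Bob leads}. \]
Thus $|F|,|G|\leq1$. The players follow the refined neutral run, with at most two interruptions.
\begin{enumerate}
\item If, before time $\tau$, the leader is about to make a first step of the chosen level $\ell$, the leader announces $\ell$. Then $s$ is queried, and the other player announces a sign $\zeta$ with probability $(1+\zeta G)/2$. From then on the leader plays $1+\sigma\zeta F$ and the other player plays $1+\zeta G$.
\item If $\tau$ is not the end of the run, the player about to move announces the sign of his or her bias. Then $s$ is queried, unless it is already known. The other player now knows both $u$ and $w$, and announces a sign $\xi$ with probability
\[ \frac{(1+\xi u)(1+\sigma\xi w)}{2(1+\sigma uw)}. \]
From then on Alice plays $1+\xi u$ and Bob plays $1+\sigma\xi w$, in place of whatever they played before.
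\end{enumerate}

\emph{Exactness.} Fix the leader and a level. The martingale $F$ vanishes until an interruption of the first kind. Hence, after summing over $\zeta$, the refined history up to time $\tau$ has density
\[ \frac12\sum_{\zeta=\pm1}(1+\sigma\zeta F)(1+\zeta G)=1+\sigma FG \]
with respect to $P$. This also holds when $1+\zeta G=0$ at the interruption, because a nonnegative martingale stays at zero. If no level is picked, the density is $1$. Each pair consisting of a leader and a level has probability $2\lambda_\ell^2$, so by \eqref{eq:scales} the average density is $1+\sigma u_\tau w_\tau$.

After summing over $\xi$, the continuation beyond $\tau$ has conditional density $(1+\sigma uw)/(1+\sigma u_\tau w_\tau)$, whatever the leader, the level and $\zeta$ were. The whole run therefore has density $1+\sigma uw$, and (U2) follows from Lemma \ref{lem:rankone}.

\emph{Probability of a query.} Until the first interruption the run is neutral. Let $u^*$ and $w^*$ be the maxima of $|u|$ and $|w|$ in the neutral run. Alice makes a step of level $\ell<N$ only if $\lambda_\ell\leq2u^*$, and the sum of $4\lambda_\ell^2$ over these $\ell$ is at most $22(u^*)^2$. The same holds for Bob. Level $N$ is picked with probability $4^{1-N}$. The time $\tau$ precedes the end only if $\max(u^*,w^*)\geq1/4$. Hence
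\[ \theta\leq(11+16)\,\EE_P\bigl[(u^*)^2+(w^*)^2\bigr]+4^{1-N}\leq216\,h_0^2+4^{1-N}, \]
by Doob's inequality and Lemma \ref{lem:rankone}.

\emph{The remaining conditions.} An interruption is an additional child of the current node. It is followed by at most one oracle node and by one message of the other player, after which the run resumes at a copy of the same node. So the length grows by at most $6$. Each player uses only his or her own probabilities in $\pi$, along the current path and at the current node. In particular no unqueried oracle bit is needed. This proves (U1).

The record lists the depth in $\pi$ and the announcements of each interruption, which leaves at most $(1+2TN)(1+4T)$ possibilities. Given $\omega$, the law of $\Pi$ differs from $P$ in total variation by at most the conditional probability of a query. The two conditional laws are thus within $2\theta$ of each other, and \eqref{eq:bit} gives (U3).
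\end{proof}

\subsection{A uniform simulation for disjointness}\label{sec:disj}

A protocol can learn $\sigma$ from the sign source with two bits. We now hide the two signs in one of $k$ cells, which raises the price by a factor of order $k$.

For $x,y\in\ZZ_4$ let $V(x,y)=1$ if $x+y\in\{2,3\}$ and $V(x,y)=0$ otherwise. Adding $2$ to either argument flips $V$. Let $\nu_s$ be uniform on the eight points of $V^{-1}(s)$. We identify $x,y\in\ZZ_4^k$ with the subsets
\[ \{(j,x_j):1\leq j\leq k\},\qquad \{(j,t):V(t,y_j)=1\} \]
of $\{1,\dots,k\}\times\ZZ_4$. These sets have exactly $\sum_jV(x_j,y_j)$ common elements.

\begin{defn}[Disjointness source]
Choose $J$ uniformly in $\{1,\dots,k\}$. Draw the cells $Z_j=(X_j,Y_j)$ independently, with $Z_J\sim\nu_s$ and $Z_j\sim\nu_0$ for $j\neq J$. The \emph{hint} $D_j$ reveals either $X_j$ or $Y_j$, according to a fair coin which is part of the hint. The side information is $S=(J,D_{-J},r)$, where $D_{-J}=(D_j)_{j\neq J}$ and $r=(X_J\bmod2,\,Y_J\bmod2)$.
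\end{defn}

From here on, subscripts on $Z$ refer to the cells of one block. The pair $r$ is uniform on $\{0,1\}^2$ for both values of $s$, so the law of $S$ does not depend on $s$. Under $\mu_s$ the two sets have exactly $s$ common elements.

\begin{thm}\label{thm:disj}
There are absolute constants $C_1,C_2$ with the following property. Let $T\geq1$, $0<\eps\leq1$ and $k\geq C_1\ln(2kT/\eps)$, and put $N=1+\lceil\log_4(k/\eps)\rceil$. Then the disjointness source has a uniform simulation for length $T$ with $(1+2TN)(1+4T)$ records and rate $(k/C_2,\eps)$.
\end{thm}

Given $S$, the disjointness source reduces to the sign source. Write $X_J=r_1+2\xi'$ and $Y_J=r_2+2\eta'$ with $\xi',\eta'\in\{0,1\}$, and put
\[ \xi=(-1)^{\xi'},\qquad \eta=(-1)^{\eta'+V(r_1,r_2)}. \]
Then $(\xi,\eta)$ is uniform subject to $\xi\eta=(-1)^s$. In each of the other cells the hint fixes the value of one player. So Alice can sample $X$ privately from $(S,\xi)$, and Bob can sample $Y$ privately from $(S,\eta)$. In this way a private-coin protocol $\pi$ on $(X,Y)$ gives a private-coin protocol $\pi^S$ on signs.

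Let $P_{j,d,t}$ be the law of the transcript of $\pi$ when cell $j$ equals $t\in\ZZ_4^2$ and the other cells are drawn from $\nu_0$ given $D_{-j}=d$. Define
\[ \Delta(\pi)=\EE_{j,d}\,\max_{t,t'\in\ZZ_4^2}h^2(P_{j,d,t},P_{j,d,t'}), \]
where $(j,d)$ has the law of $(J,D_{-J})$. The following lemma is proved in Appendix \ref{sec:app}. We need it for both values of $s$, since the string $z$ is arbitrary.

\begin{lem}\label{lem:info}
There are absolute constants $C_1,C_3$ such that the following holds when $0<\eps\leq1$ and $k\geq C_1\ln(2kT/\eps)$. Every private-coin protocol $\pi$ of length at most $T$, with its oracle bits fixed, satisfies
\[ k\,\Delta(\pi)\leq C_3\bigl(I_s(Z;\Pi\,|\,S)+\eps\bigr)\qquad\text{for $s=0$ and for $s=1$.} \]
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:disj}]
Draw $S$ publicly and apply Theorem \ref{thm:xor} to $\pi^S$. Each player's probabilities in $\pi^S$ are determined by $S$ and by that player's probabilities in $\pi$, so (U1)--(U3) carry over. The quantity $h_0^2$ of $\pi^S$ is one of the terms in the maximum that defines $\Delta(\pi)$. Since $4^{1-N}\leq\eps/k$, Lemma \ref{lem:info} gives
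\[ k\theta\leq216\,k\Delta(\pi)+\eps\leq(216\,C_3+1)\bigl(I_s(Z;\Pi\,|\,S)+\eps\bigr).\qedhere \]
\end{proof}

\paragraph{Putting things together} We now prove Theorem \ref{thm:main}. Let $k=\lfloor m/4\rfloor$ and let $\mu_0,\mu_1$ be the input distributions of the disjointness source. Part (i) is trivial if $c=0$. It is also trivial if $c>nm$, since we may take $\kappa\leq1$ and query all of $z$.

Otherwise put $T=7nm\geq c+6n$ and $\eps=1/n$, and let $K$ be the number of records in Theorem \ref{thm:disj}. Both $\ln(2kT/\eps)$ and $\ln(K/\eps)$ are $O(\ln(nm))$. So if $m\geq C\log n$ with $C$ large enough, the hypotheses of Theorems \ref{thm:disj} and \ref{thm:induction} hold with $\Lambda=k/C_2$. The resulting decision tree makes at most
\[ \frac{2C_2(c+2)}{k}=O(c/m) \]
queries in expectation. This proves (i).

If the protocol solves $f\circ\DISJ_m^n$ with error $\alpha$, then the tree solves $f$ with error $\alpha$. Stop the tree when it is about to exceed $c/(\kappa\delta m)$ queries. By Markov's inequality this adds at most $\delta$ to the error, which proves (ii). The lower bound in (iii) follows from (ii) with $\delta=1/12$ and error reduction. The upper bound holds because a query can be answered with $m+1$ bits. \qed

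\begin{rem}
The hypothesis $m\geq C\log n$ pays for the records. A query reveals which block was queried and when, and these $O(\log(nm))$ bits may concern the blocks that have not yet been removed. For this reason the argument gives nothing for gadgets of constant size. We also make no claim about deterministic lifting, or about the conjecture of \cite{CFKMP} for other gadgets.
\end{rem}

\appendix

\section{Proof of Lemma \ref{lem:info}}\label{sec:app}

We contract the oracle nodes. By taking $C_1$ large we may assume $k\geq2$.

\paragraph{One cell} Join two points of $V^{-1}(0)$ if they lie in the same row or column. The resulting graph is a cycle of length $8$. Under $\nu_0$ the hint selects a uniform edge of this cycle, and given the hint the cell is a uniform endpoint of that edge.

Let $\Pi$ be generated from one cell $Z_1\sim\nu_0$ by an arbitrary channel $t\mapsto P_t$. By \eqref{eq:bit}, $I(Z_1;\Pi\,|\,D_1)$ is at least $1/16$ times the sum of $h^2$ over the eight edges. Any two points of the cycle are joined by at most four edges, so
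\begin{equation}\label{eq:cycle}
h^2(P_t,P_{t'})\leq64\,I(Z_1;\Pi\,|\,D_1)\qquad\text{for all }t,t'\in V^{-1}(0).
\end{equation}
Together with \eqref{eq:upper} this gives $I(Z_1;\Pi)\leq C_4I(Z_1;\Pi\,|\,D_1)$ for an absolute constant $C_4\geq1$. Equivalently, $I(D_1;\Pi)\leq(1-1/C_4)I(Z_1;\Pi)$.

An inequality of this kind extends to independent copies, as in \cite{AG}. If $Z$ consists of any number of independent cells with law $\nu_0$, and $\Pi$ is generated from $Z$, then
\[ I(D;\Pi)=\sum_jI(D_j;\Pi\,|\,D_{<j})\leq\Bigl(1-\frac1{C_4}\Bigr)\sum_jI(Z_j;\Pi\,|\,D_{<j})\leq\Bigl(1-\frac1{C_4}\Bigr)\sum_jI(Z_j;\Pi\,|\,Z_{<j}). \]
The last step holds because $Z_j$ is independent of $Z_{<j}$, and $D_{<j}$ is generated from $Z_{<j}$. Therefore
\begin{equation}\label{eq:hints}
I(Z;\Pi)\leq C_4\,I(Z;\Pi\,|\,D).
\end{equation}

\paragraph{The case $s=0$} Fix $j$ and $d$, and put $\iota=I_0(Z_j;\Pi\,|\,D_j,D_{-j}=d)$. By \eqref{eq:cycle}, the laws $P_{j,d,t}$ with $t\in V^{-1}(0)$ are within Hellinger distance $8\sqrt\iota$ of each other. A point of $V^{-1}(1)$ is moved into $V^{-1}(0)$ by flipping $\eta$. By the last inequality of Lemma \ref{lem:rankone}, this changes the law by at most $16\sqrt\iota$. So all sixteen laws are within $40\sqrt\iota$ of each other. Averaging over $j$ and $d$ gives
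\begin{equation}\label{eq:zero}
k\,\Delta(\pi)\leq1600\sum_jI_0(Z_j;\Pi\,|\,D)\leq1600\,I_0(Z;\Pi\,|\,D)\leq1600\,I_0(Z;\Pi).
\end{equation}
Here we used that the cells are independent given $D$, and that $D$ is generated from $Z$.

Since $r$ is a function of $Z_J$, the chain rule shows that for both values of $s$,
\begin{equation}\label{eq:side}
I_s(Z;\Pi\,|\,S)\geq I_s(Z_{-J};\Pi\,|\,J,Z_J,D_{-J}).
\end{equation}
For $s=0$, by the independence of the cells, the right side is at least
\[ \frac1k\sum_{j'}\sum_{j\neq j'}I_0(Z_j;\Pi\,|\,Z_{j'},D_{-j'})\geq\Bigl(1-\frac1k\Bigr)\sum_jI_0(Z_j;\Pi\,|\,D). \]
The first inequality of \eqref{eq:zero} now proves the lemma for $s=0$.

We note one more consequence of Lemma \ref{lem:rankone}. Applying its second inequality to $\pi^S$ and averaging over $S$, we get
\begin{equation}\label{eq:adv}
\TV(\text{law of $\Pi$ under $\mu_0$},\ \text{law of $\Pi$ under $\mu_1$})\leq\Delta(\pi).
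\end{equation}

\paragraph{The case $s=1$} We proceed in three steps.

\emph{Step 1: removing the side information.} Under $\mu_1$ the index $J$ is a function of $Z$, so
\[ I_1(Z;\Pi)=I_1(J,Z_J;\Pi)+I_1(Z_{-J};\Pi\,|\,J,Z_J). \]
By \eqref{eq:hints} and \eqref{eq:side}, the second term is at most $C_4I_1(Z;\Pi\,|\,S)$. For the first term, note that $(J,Z_J)$ is uniform on $8k$ values. Given the value $(j,t)$, the transcript has law $\EE_dP_{j,d,t}$. Its law under $\mu_0$ is $Q=\EE_d\EE_{t'\sim\nu_0}P_{j,d,t'}$, for every $j$. By \eqref{eq:upper} with this $Q$ and the convexity of $h^2$, the first term is $O(\ln k)\Delta(\pi)$. Thus
\begin{equation}\label{eq:ext}
I_1(Z;\Pi)\leq O(\ln k)\,\Delta(\pi)+C_4\,I_1(Z;\Pi\,|\,S).
\end{equation}

\emph{Step 2: a stopped protocol.} We define a protocol $\pi'$, with transcript $\Pi'$, in which the player who is about to speak may stop the run instead. For a node $v$ and an input $x$ of its owner, let $\rho'_s(v,x)$ be the probability under $\mu_s$ that the owner has input $x$ and that $\pi'$ reaches $v$. The owner stops at $v$ if
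\[ \rho'_1(v,x)<\tfrac12\rho'_0(v,x), \]
and otherwise acts as in $\pi$. This defines $\pi'$ from the root down. Let $\beta_s$ be the probability of stopping under $\mu_s$. The rule gives $\beta_1\leq\beta_0/2$, so \eqref{eq:adv} applied to $\pi'$ yields
\begin{equation}\label{eq:beta}
\beta_0\leq2(\beta_0-\beta_1)\leq2\Delta(\pi').
\end{equation}

Let $\rho_1(v,x)\geq\rho'_1(v,x)$ be the corresponding probability for $\pi$. Let $Q_v$ be the law of the message at $v$, given that $\pi$ reaches $v$ under $\mu_1$ (and arbitrary if it never does). By the chain rule,
\[ I_1(Z;\Pi)=\sum_{v,x}\rho_1(v,x)\,\KL\bigl(p_v(\cdot\,|\,x)\,\|\,Q_v\bigr). \]
Let $Q'$ be the law on transcripts of $\pi'$ which at each node $v$ stops with probability $\eps/(2T)$ and otherwise follows $Q_v$. The information $I_0(Z;\Pi')$ is at most the expected divergence of the law of $\Pi'$ given $Z$ from $Q'$. We expand this divergence node by node, with weights $\rho'_0(v,x)$.
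\begin{itemize}
\item A pair $(v,x)$ at which the owner stops contributes $\ln(2T/\eps)$.
\item Any other pair contributes at most $\KL(p_v(\cdot\,|\,x)\|Q_v)+\eps/T$, and it satisfies $\rho'_0(v,x)\leq2\rho_1(v,x)$.
\end{itemize}
The weights sum to at most $T$. Hence
\[ I_0(Z;\Pi')\leq2I_1(Z;\Pi)+\beta_0\ln(2T/\eps)+\eps. \]
Combine this with \eqref{eq:beta} and with \eqref{eq:zero} for $\pi'$. When $k\geq6400\ln(2T/\eps)$ the term in $\beta_0$ can be absorbed, and we obtain
\begin{equation}\label{eq:stopped}
k\,\Delta(\pi')\leq3200\bigl(2I_1(Z;\Pi)+\eps\bigr).
\end{equation}

\emph{Step 3: returning to $\pi$.} Fix $j$ and $d$. Write $P_t$ and $P'_t$ for the laws $P_{j,d,t}$ of $\pi$ and of $\pi'$, and let $\beta(t)$ be the probability of stopping under $P'_t$. On the leaves of $\pi$ we have $P_t\geq P'_t$. By the Cauchy--Schwarz inequality, the stopped transcripts contribute at most $\sqrt{\beta(t)\beta(t')}$ to $\sum\sqrt{P'_tP'_{t'}}$. Therefore
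\[ h^2(P_t,P_{t'})\leq h^2(P'_t,P'_{t'})+\sum_{t''\in\ZZ_4^2}\beta(t''). \]
The average of the last sum over $j$ and $d$ is $8\beta_0+8\beta_1\leq12\beta_0$. By \eqref{eq:beta} it follows that $\Delta(\pi)\leq25\Delta(\pi')$. Now \eqref{eq:stopped} and \eqref{eq:ext} give
\[ k\,\Delta(\pi)\leq O(\ln k)\,\Delta(\pi)+O\bigl(I_1(Z;\Pi\,|\,S)+\eps\bigr). \]
If $C_1$ is large enough, the first term on the right is at most half of the left side. This proves the lemma. \qed

\begin{thebibliography}{CFKMP21}

\bibitem[ABK21]{ABK} A.~Anshu, S.~Ben-David and S.~Kundu. On query-to-communication lifting for adversary bounds. In \emph{Proc.\ CCC}, 2021.

\bibitem[AG76]{AG} R.~Ahlswede and P.~G\'acs. Spreading of sets in product spaces and hypercontraction of the Markov operator. \emph{Ann.\ Probab.}, 4, 1976.

\bibitem[BB20]{BB} S.~Ben-David and E.~Blais. A tight composition theorem for the randomized query complexity of partial functions. In \emph{Proc.\ FOCS}, 2020.

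\bibitem[BJKS04]{BJKS} Z.~Bar-Yossef, T.~S.~Jayram, R.~Kumar and D.~Sivakumar. An information statistics approach to data stream and communication complexity. \emph{J.\ Comput.\ System Sci.}, 68, 2004.

\bibitem[BM13]{BM} M.~Braverman and A.~Moitra. An information complexity approach to extended formulations. In \emph{Proc.\ STOC}, 2013.

\bibitem[CFKMP21]{CFKMP} A.~Chattopadhyay, Y.~Filmus, S.~Koroth, O.~Meir and T.~Pitassi. Query-to-communication lifting using low-discrepancy gadgets. \emph{SIAM J.\ Comput.}, 50, 2021. arXiv:1904.13056.

\bibitem[FP13]{FP} H.~Fawzi and P.~A.~Parrilo. Exponential lower bounds on fixed-size psd rank and semidefinite extension complexity. arXiv:1311.2571, 2013.

\bibitem[GJPW18]{GJPW} M.~G\"o\"os, T.~S.~Jayram, T.~Pitassi and T.~Watson. Randomized communication versus partition number. \emph{ACM Trans.\ Comput.\ Theory}, 10, 2018.

\bibitem[GLSS19]{GLSS} D.~Gavinsky, T.~Lee, M.~Santha and S.~Sanyal. A composition theorem for randomized query complexity via max-conflict complexity. In \emph{Proc.\ ICALP}, 2019.

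\bibitem[GP18]{GP} M.~G\"o\"os and T.~Pitassi. Communication lower bounds via critical block sensitivity. \emph{SIAM J.\ Comput.}, 47, 2018.

\bibitem[GPW20]{GPW} M.~G\"o\"os, T.~Pitassi and T.~Watson. Query-to-communication lifting for BPP. \emph{SIAM J.\ Comput.}, 49, 2020.

\bibitem[Iye25]{Iyer} S.~Iyer. Lifting for arbitrary gadgets. arXiv:2503.24351, 2025.

\bibitem[JKS03]{JKS} T.~S.~Jayram, R.~Kumar and D.~Sivakumar. Two applications of information complexity. In \emph{Proc.\ STOC}, 2003.

\bibitem[KS92]{KS} B.~Kalyanasundaram and G.~Schnitger. The probabilistic communication complexity of set intersection. \emph{SIAM J.\ Discrete Math.}, 5, 1992.

\bibitem[KW15]{KW} V.~Kaibel and S.~Weltge. A short proof that the extension complexity of the correlation polytope grows exponentially. \emph{Discrete Comput.\ Geom.}, 53, 2015.

\bibitem[MM22]{MM} Y.~Manor and O.~Meir. Lifting with inner functions of polynomial discrepancy. In \emph{Proc.\ RANDOM}, 2022. arXiv:2404.07606.

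\bibitem[Raz92]{Raz} A.~A.~Razborov. On the distributional complexity of disjointness. \emph{Theoret.\ Comput.\ Sci.}, 106, 1992.

\bibitem[RM99]{RM} R.~Raz and P.~McKenzie. Separation of the monotone NC hierarchy. \emph{Combinatorica}, 19, 1999.

\bibitem[Saw26]{Saw} P.~Sawettamalya. Weak composition theorems for randomized communication. arXiv:2611.16192, 2026.

\end{thebibliography}

\end{document}
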